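\documentclass[11pt,reqno]{amsart}
\usepackage{amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{coro}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[equation]{Definition}
\newtheorem{exas}[equation]{Examples}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\tK}{\widetilde{K}}
\newcommand{\triqui}{\vartriangleleft}
\newcommand{\iso}{\overset\cong\longrightarrow}
\DeclareMathOperator{\wdim}{wdim}
\DeclareMathOperator{\hgt}{ht}
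\DeclareMathOperator{\hd}{hd}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator*{\colim}{colim}

\title[Nil groups, flat dimension, and $C^*$-algebras]{Nil groups, flat dimension, and $C^*$-algebras without stabilization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Algebraic $K$-theory is known to be invariant under polynomial extensions for commutative $C^*$-algebras and for suitably stabilized ones. We prove that for an arbitrary $C^*$-algebra $\fA$ the map $K_n(\fA)\to K_n(\fA[t_1,\dots,t_r])$ is an isomorphism whenever $n\ge r-1$. In particular $NK_n(\fA)=0$ for all $n\ge 0$. This includes the one-variable case of Rosenberg's $K_0$-regularity conjecture; the case of several variables is left open. We also obtain a Pimsner--Voiculescu sequence for the algebraic $K$-theory of algebraic crossed products by $\Z$. The proof rests on a theorem about rings which need not be coherent: if $R$ has weak global dimension at most $d$, with $d\ge2$, then $NK_n(R)=0$ for $n\ge d$. We show that this bound is sharp, and deduce that every algebra of finite Hochschild dimension over a field is $K$-regular.
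\end{abstract}

\maketitle

\section{Introduction}
Let $A$ be a ring and $n\in\Z$. Bass' Nil group is
\[
NK_n(A)=\coker(K_n(A)\to K_n(A[t])).
\]
The ring $A$ is \emph{$K_n$-regular} if $K_n(A)\to K_n(A[t_1,\dots,t_r])$ is bijective for every $r$, and \emph{$K$-regular} if this holds for all $n$. In the latter case $K_*(A)$ agrees with Weibel's homotopy $K$-theory $KH_*(A)$. Rosenberg conjectured that every $C^*$-algebra $\fA$ is $K_0$-regular (\cite{ros}; see also \cite[\S4]{mah}).

The known results are of two kinds. Commutative $C^*$-algebras are $K$-regular by a theorem of Corti\~nas and Thom \cite{ct}, since extended by Aoki \cite{aok1}; the proofs use algebraic geometry. For noncommutative $\fA$ one stabilizes first. Thus the $C^*$-tensor products of $\fA$ with the compact operators $\cK$ and with the Cuntz algebra $\mathcal{O}_\infty$ are $K$-regular (\cite{ros2}, \cite{mah}; see also \cite{cp}). Abadie and Corti\~nas \cite{ac} introduced much smaller stabilizations $I_{S(\fA)}$, one for each symmetric ideal $S\triqui\ell^\infty$, and Corti\~nas proved in \cite[\S7.1]{cor} that
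\[
K_*(I_{c_0(\fA)})\iso KH_*(I_{c_0(\fA)}).
\]
These arguments depend on an infinite repetition which takes place inside the stabilization. They do not apply to the ideal $c_f$ of finitely supported sequences, for which $I_{c_f(\fA)}=M_\infty\fA$ has the $K$-theory of $\fA$ itself.

In this article we treat the unstabilized case. We prove in Theorem \ref{thm:main} that for every $C^*$-algebra $\fA$ and every $r\ge1$,
\begin{equation}\label{intro:main}
K_n(\fA)\iso K_n(\fA[t_1,\dots,t_r])\qquad(n\ge r-1).
\end{equation}
In particular
\begin{equation}\label{intro:nk}
NK_n(\fA)=0\qquad(n\ge0).
\end{equation}
We do not settle Rosenberg's conjecture in full. Formula \eqref{intro:main} covers each number of variables in all but finitely many nonnegative degrees, but in degree zero it covers one variable only. Nor does it imply that $K_*(\fA)=KH_*(\fA)$.

The variables in \eqref{intro:main} may be twisted by automorphisms. As a consequence, if $\alpha$ is an automorphism of a unital $C^*$-algebra, then for $n\ge0$ the algebraic crossed product fits into an exact sequence (Corollary \ref{cor:pv})
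\begin{equation}\label{intro:pv}
K_n(\fA)\xrightarrow{1-\alpha_*}K_n(\fA)\to K_n(\fA\#\Z)\to K_{n-1}(\fA)\xrightarrow{1-\alpha_*}K_{n-1}(\fA).
\end{equation}

The classical source of vanishing theorems for Nil groups is d\'evissage, which requires the ring to be regular coherent \cite{wald}. This is not available here: a regular coherent ring has $K_{-1}=0$ \cite{schl}, whereas $K_{-1}(C(S^1))=\Z$ (see \cite{ct}). We use weak global dimension instead. We show in Theorem \ref{thm:tensor} that for any unital ring $R$ and any $d\ge2$,
\begin{equation}\label{intro:wdim}
\wdim R\le d\ \Longrightarrow\ NK_n(R)=0\quad(n\ge d).
\end{equation}
The flatness properties found by Wodzicki \cite{wod} imply that $\wdim\fA\le2$. We construct a double suspension of $\fA$ which still has weak dimension at most two (Propositions \ref{prop:susp1} and \ref{prop:susp2}), and \eqref{intro:nk} follows. Another consequence of \eqref{intro:wdim} is that an algebra of finite Hochschild dimension over a field is $K$-regular (Corollary \ref{cor:smooth}).

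We deduce \eqref{intro:wdim} from a theorem on coconnective extensions of $R$ (Theorem \ref{thm:aug}). For regular coherent $R$, and more generally in the presence of a bounded $t$-structure, theorems of this kind are due to Burklund and Levy \cite{bl} and, with sharp estimates, to Efimov \cite{efi}. Efimov asks in his introduction for a version in which coherence fails by a bounded amount; Theorem \ref{thm:aug} is such a version for augmented rings. Its proof uses the work of Land and Tamme on pushouts \cite{lt} and a tower of cell attachments like that of \cite{efi}. It uses neither d\'evissage nor the theorem of the heart. Instead we reduce to a statement about $K_0$, which follows from Lazard's theorem.

A preprint of Vogel \cite[Theorem 2]{vog} asserts that Nil groups vanish in all degrees for a class of rings containing those of finite weak dimension. That statement would imply \eqref{intro:main} and \eqref{intro:wdim} with no restriction on $n$, but it does not hold in the generality claimed. In Theorem \ref{thm:sharp} we give, for each $d\ge2$, an elementary example with
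\[
\wdim R\le d,\qquad NK_{d-1}(R)\ne0.
\]

The sections are arranged as follows. Section \ref{sec:prelis} fixes notation and introduces two factorization properties of matrices. In Section \ref{sec:flat} we verify them for $C^*$-algebras and for their quotients by certain nonclosed ideals. The two suspensions are constructed in Section \ref{sec:exci}. Section \ref{sec:aug} is purely algebraic and contains Theorem \ref{thm:aug}. The results on Nil groups are proved in Section \ref{sec:nil}.

\section{Preliminaries}\label{sec:prelis}
\numberwithin{equation}{subsection}

\subsection{\texorpdfstring{$K$}{K}-theory and crossed products}
We write $K$ for nonconnective $K$-theory. It commutes with filtering colimits. We use the localization theorem in the following form (\cite{nee}, \cite{schl}, \cite{bgt}). Let $\cM$ be a compactly generated stable $\infty$-category, $\cM^c$ its subcategory of compact objects, and $L\in\cM^c$. Put $L^\perp=\{X:\Hom(L,X)=0\}$. Then the inclusion $L^\perp\subset\cM$ has a left adjoint, which induces a cofiber sequence
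\begin{equation}\label{seq:loc}
K(\End L)\to K(\cM^c)\to K((L^\perp)^c).
\end{equation}

A ring has \emph{local units} if each finite subset has an idempotent two-sided unit. Such a ring is a filtering union of unital rings, so it satisfies excision. An example is the ring $\bigoplus_{E,E'}\Hom(E,E')$ of a small additive category; its $K$-theory is that of the category.

Monoids always act by automorphisms, and by $*$-automorphisms in the case of $C^*$-algebras. If a monoid $G$ acts on a ring $A$, the \emph{crossed product} $A\#G$ is $A\otimes\Z[G]$ with multiplication
\[
(a\#g)(b\#h)=ag(b)\#gh.
\]
We say that $G$ has \emph{dimension at most $c$} if $G=G_0\times\N^s$, where $G_0$ is a group whose rational homological dimension satisfies $\hd_\Q G_0+s\le c$.

\subsection{Weak dimension and factorization of matrices}
Modules are right modules unless otherwise stated. The weak dimension $\wdim A$ of a unital ring is the supremum of the flat dimensions of its modules.

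\begin{lem}\label{lem:wdim}
If a monoid $G$ of dimension at most $c$ acts on a unital $\Q$-algebra $A$, then $\wdim(A\#G)\le\wdim A+c$.
\end{lem}
\begin{proof}
If $G$ is a group, use the spectral sequence
\[
H_p(G,\Tor^A_q(E,E'))\Rightarrow\Tor^{A\#G}_{p+q}(E,E').
\]
If $G=\N$, with generator $t$, then $T=A\#\N$ is free as a left $A$-module, and each $T$-module $E$ fits into an exact sequence
\[
0\to(E\otimes_AAt)\otimes_AT\to E\otimes_AT\to E\to0.
\]
The general case is obtained by iteration.
\end{proof}

\begin{defi}
A ring has the \emph{factorization property} (FP) if, whenever $a,b,c$ are finite matrices over it with $ab=0$ and $bc=0$, there are matrices $b_1,b_2$ with
\[
b=b_1b_2,\qquad ab_1=0,\qquad b_2c=0.
\]
\end{defi}

\begin{lem}\label{lem:fp}\leavevmode
\begin{itemize}
\item[i)] A unital ring with the \textup{FP} has weak dimension at most $2$.
\item[ii)] If a $\Q$-algebra $A$ with local units has the \textup{FP}, so does its unitalization $A\oplus\Q$.
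\end{itemize}
\end{lem}
\begin{proof}
By the equational criterion for flatness, the FP says that the kernel of every matrix $a$ is flat. Thus finitely presented modules have flat dimension at most $2$, and i) follows by passing to filtering colimits.

For ii), let $a,b,c$ be matrices over $A\oplus\Q$ with $ab=0$ and $bc=0$, and let $\alpha,\beta,\gamma$ be their scalar parts. Choose an idempotent $p\in A$ which is a unit for the entries of $a-\alpha$, $b-\beta$ and $c-\gamma$. Then $p$ commutes with the entries of $a$, and $a=pa+(1-p)\alpha$; similarly for $b$ and $c$. The FP for $pa,pb,pc$ gives $pb=b'_1b'_2$. Write $\beta=\beta_1\beta_2$ with $\beta_1$ injective and $\beta_2$ surjective, so that $\alpha\beta_1=0$ and $\beta_2\gamma=0$. Now take
\[
b_1=\begin{pmatrix}pb'_1&(1-p)\beta_1\end{pmatrix},\qquad
b_2=\begin{pmatrix}b'_2p\\(1-p)\beta_2\end{pmatrix}.\qedhere
\]
\end{proof}

The next definition is modelled on the annihilator condition in the triple factorization property of Suslin and Wodzicki \cite{sw}.

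\begin{defi}
Let $A$ be a unital ring. A module $E$ is \emph{strictly flat} if every homomorphism $x:A^m\to E$ factors as
\[
A^m\xrightarrow{h}A^p\xrightarrow{y}E\qquad\text{with }\ker h=\ker x.
\]
The ring $A$ has the \emph{strict factorization property} (SFP) if, whenever $u,f$ are finite matrices over $A$ with $uf=0$, there are matrices $g,h$ with
\[
f=gh,\qquad ug=0,\qquad\ker h=\ker f.
\]
\end{defi}

Strictly flat modules are flat, by the equational criterion, and the SFP implies the FP.

\begin{lem}\label{lem:kernel}
Direct sums of strictly flat modules are strictly flat. If $A$ has the \textup{SFP}, so is the kernel of any homomorphism $\phi:E\to E'$ between strictly flat modules.
\end{lem}
\begin{proof}
A map from $A^m$ to a direct sum has finitely many nonzero components, and we may factor each of them. For the second assertion let $x:A^m\to\ker\phi\subset E$. Write $x=yf$ with $y:A^p\to E$ and $\ker f=\ker x$. Next write $\phi y=y'u$, where $u$ is a matrix with $\ker u=\ker(\phi y)$. Since $\phi yf=0$ we have $uf=0$. Let $f=gh$ be given by the SFP. Then $yg$ takes values in $\ker\phi$, $x=(yg)h$, and $\ker h=\ker x$.
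\end{proof}

\section{Flatness properties of \texorpdfstring{$C^*$}{C*}-algebras}\label{sec:flat}
\numberwithin{equation}{section}

Let $\fD$ be a unital $C^*$-algebra and $x$ a finite matrix over $\fD$, with polar decomposition $x=v|x|$ over the bidual. For $0<\alpha<1$ put $x_\alpha=v|x|^\alpha$. This is a norm limit of matrices $xp(x^*x)$ with $p$ a polynomial, so its entries are in $\fD$. For the same reason, if $e$ is a projection and the entries of $x$ are in $\fD e$, or in $e\fD$, then so are those of $x_\alpha$. We have
\[
x=x_\alpha|x|^{1-\alpha},\qquad x_\alpha^*x_\alpha=|x|^{2\alpha},\qquad x_\alpha x_\alpha^*=|x^*|^{2\alpha}.
\]

Call a two-sided ideal $J\triqui\fD$, not necessarily closed, \emph{saturated} if
\[
x^*x\le a,\ \ a\in J\ \Longrightarrow\ x\in J.
\]
Such an ideal is self-adjoint, since $x\in J$ implies $xx^*\in J$. Looking at diagonal entries, we see that a matrix $x$ has entries in $J$ as soon as $x^*x$ or $xx^*$ does. Ideals closed under square roots are studied in \cite{gkt}.

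\begin{exas}\label{exas:sat}
Closed ideals are saturated. So is the ideal $J_S\triqui\cB(\ell^2)$ which corresponds to a symmetric ideal $S\triqui\ell^\infty$ closed under $\alpha\mapsto\sqrt{|\alpha|}$, as one sees by comparing singular values. This is the condition on $S$ used in \cite[\S3]{cor}.
\end{exas}

\begin{prop}\label{prop:sfp}
If $J\triqui\fD$ is saturated, then $\fD/J$ has the \textup{SFP}.
\end{prop}
\begin{proof}
Write $\equiv$ for congruence of matrices modulo $J$. Since $(|f|x)^*(|f|x)=(fx)^*(fx)$ and $(|f|^{1/2}x)^*(|f|^{1/2}x)=x^*|f|x$, we have
\begin{equation}\label{eq:root}
fx\equiv0\ \Longrightarrow\ |f|x\equiv0\ \Longrightarrow\ |f|^{1/2}x\equiv0.
\end{equation}
Suppose that $uf\equiv0$, and put $g=f_{1/2}$ and $h=|f|^{1/2}$. Then $f=gh$, and by \eqref{eq:root} the matrices $f$ and $h$ have the same kernel over $\fD/J$. Applying \eqref{eq:root} to $f^*u^*\equiv0$ gives $(ug)(ug)^*=u|f^*|u^*\equiv0$. Hence $ug\equiv0$.
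\end{proof}

\begin{prop}\label{prop:proj}
Let $e\in\fD$ be a projection.
\begin{itemize}
\item[i)] The algebraic ideal $\fD e\fD$ is saturated.
\item[ii)] The $e\fD e$-module $\fD e$ is strictly flat.
\end{itemize}
\end{prop}
\begin{proof}
Suppose $x^*x\le a=\sum_ia_ieb_i$. Let $w$ be the column with entries $ea_i^*$ and $eb_i$. As $a$ is self-adjoint,
\[
a=\tfrac12\sum_i(a_ieb_i+b_i^*ea_i^*)\le w^*w.
\]
The inequality $x^*x\le w^*w$ implies that $x=u(w^*w)^{1/4}$ for some $u\in\fD$ \cite[Proposition 1.4.5]{ped}. Thus $x=uw_{1/4}^*w_{1/4}$. The entries of $w_{1/4}$ lie in $e\fD$, which proves i).

A homomorphism $(e\fD e)^m\to\fD e$ is a row $x$ with entries in $\fD e$. In the factorization $x=x_{1/2}|x|^{1/2}$, the first factor is again such a row and the second lies in $M_m(e\fD e)$. By \eqref{eq:root} for $J=0$, the kernels of $x$ and $|x|^{1/2}$ agree.
\end{proof}

\section{Excision and two suspensions}\label{sec:exci}

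In this section $G$ is any monoid. Naturality in $G$ refers to homomorphisms of monoids which are compatible with the actions.

\begin{lem}\label{lem:corner}
Let $D$ be a unital ring, $e\in D$ an idempotent, $A=eDe$ and $J=DeD$. Assume that $De$ is a strictly flat $A$-module, and that $y=0$ whenever $y\in eD$ and $yDe=0$.
\begin{itemize}
\item[i)] $\wdim(D/J)\le\wdim D$.
\item[ii)] If $G$ acts on $D$ and fixes $e$, there is a cofiber sequence, natural in $G$,
\[
K(A\#G)\to K(D\#G)\to K((D/J)\#G).
\]
\end{itemize}
\end{lem}
\begin{proof}
We first show that the surjection $De\otimes_AeD\to J$ is injective. Write an element of its kernel as $x\otimes z$, with $x$ a row over $De$, $z$ a column over $eD$, and $xz=0$. Factor $x=yh$, with $h$ a matrix over $A$ and $\ker h=\ker x$. For each $v\in De$, the column $zv$ has entries in $A$ and lies in $\ker x$. Therefore $hzv=0$ for all $v$. It follows that $hz=0$ and $x\otimes z=y\otimes hz=0$.

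Since $De$ is flat over $A$, the $D$-module $J=De\otimes_AeD$ is flat, and $J\otimes_DD/J=0$. So $D/J\otimes^L_DD/J=D/J$. Hence the Tor groups of $D/J$-modules may be computed over $D$, which gives i).

For ii) put $D'=D\#G$ and $A'=eD'e=A\#G$. The $A'$-module $D'e=De\otimes_AA'$ is flat, and
\[
D'e\otimes^L_{A'}eD'=De\otimes_AeD'=J\#G.
\]
Apply \eqref{seq:loc} to $L=eD'$ in the derived category of $D'$. The image of $D'$ in $L^\perp$ is the cofiber of $D'e\otimes^L_{A'}eD'\to D'$, which is $(D/J)\#G$. Thus $L^\perp$ is the derived category of this ring.
\end{proof}

The first suspension is the Hilbert module version of a construction of Aoki \cite[\S4]{aok2}. The ideal by which we divide is not closed. Dividing by its closure would give a suspension of the stabilization of $\fA$.

\begin{prop}\label{prop:susp1}
Let $\fA$ be a unital $C^*$-algebra. There is a unital $\Q$-algebra $Q$ with the \textup{SFP} such that every action of a monoid $G$ on $\fA$ induces one on $Q$, and
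\[
K_{n+1}(Q\#G)\cong K_n(\fA\#G)\qquad(n\in\Z)
\]
naturally in $G$.
\end{prop}
\begin{proof}
Let $\fD$ be the $C^*$-algebra of adjointable operators on the Hilbert module $\ell^2(\N,\fA)$, and let $e$ be the projection onto the first coordinate. Then $e\fD e=\fA$. Put $Q=\fD/\fD e\fD$. By Propositions \ref{prop:sfp} and \ref{prop:proj}, $Q$ has the SFP and $\fD e$ is strictly flat. If $y\in e\fD$ and $y\fD e=0$, then $yy^*=0$, so $y=0$. The monoid $G$ acts coordinatewise on $\ell^2(\N,\fA)$, and hence on $\fD$ by conjugation, fixing $e$.

By Lemma \ref{lem:corner} it remains to show that $K(\fD\#G)=0$. A bijection $\N\times\N\cong\N$ turns $x\mapsto\mathrm{diag}(x,x,\dots)$ into a unital equivariant endomorphism $\phi$ of $\fD$. There are isometries $s_0,s_1\in\fD$, induced by injections $\N\to\N$ with complementary ranges, such that
\[
s_0xs_0^*+s_1\phi(x)s_1^*=\phi(x).
\]
They are fixed by $G$, so the same identity holds in $\fD\#G$. Thus $\fD\#G$ is an infinite sum ring \cite{wag}, and its $K$-theory vanishes.
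\end{proof}

The second suspension is algebraic.

\begin{prop}\label{prop:susp2}
Let $Q$ be a unital $\Q$-algebra with the \textup{SFP}. There is a unital $\Q$-algebra $R$ with $\wdim R\le2$ such that every action of a monoid $G$ on $Q$ induces one on $R$, and
\[
K_{n+1}(R\#G)\cong K_{n+1}(\Q[G])\oplus K_n(Q\#G)\qquad(n\in\Z)
\]
naturally in $G$.
\end{prop}
\begin{proof}
Fix an infinite set $\Omega$ of cardinality at least that of $Q$. Let $\cF$ be the category whose objects are the strictly flat $Q$-modules with underlying set contained in $\Omega$, together with one additional object, the module $Q$. Morphisms are module homomorphisms. By Lemma \ref{lem:kernel}, $\cF$ is closed, up to isomorphism, under countable direct sums and kernels. Put
\[
D_0=\bigoplus_{E,E'\in\cF}\Hom_Q(E,E'),\qquad D=D_0\oplus\Q,\qquad e=\mathrm{id}_Q,\qquad R=D/DeD.
\]

Matrices $a,b,c$ over $D_0$ may be regarded as morphisms between finite sums of objects of $\cF$. If $ab=0$ and $bc=0$, let $b_1$ be a kernel of $a$ and write $b=b_1b_2$. Since $b_1$ is injective, $b_2c=0$. So $D_0$ has the FP, and $\wdim D\le2$ by Lemma \ref{lem:fp}. Moreover
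\[
eDe=Q,\qquad De=\bigoplus_EE,\qquad eD=\bigoplus_E\Hom_Q(E,Q).
\]
Thus the hypotheses of Lemma \ref{lem:corner} hold, and $\wdim R\le2$.

Let $g$ be an automorphism of $Q$. For $E\in\cF$ other than the additional object, let $gE$ be the same abelian group, with $q\in Q$ acting as $g^{-1}(q)$ does on $E$, and let $\theta_g:E\to gE$ be the identity. For the additional object put $gQ=Q$ and $\theta_g=g$. In both cases $\theta_g$ is a $g$-semilinear bijection, and $\theta_g\theta_h=\theta_{gh}$. Conjugation by the $\theta_g$ extends any action of $G$ on $Q$ to an action on $D$ which fixes $e$.

The ring $D_0\#G$ is the ring of the additive category which has the objects of $\cF$ and the morphism groups
\[
\bigoplus_{g\in G}\{g\text{-semilinear maps }E\to E'\}.
\]
On this category the additive functor $\Phi(E)=E^{(\N)}$ satisfies $\mathrm{id}\oplus\Phi\cong\Phi$. Hence $K(D_0\#G)=0$, and by excision $K(D\#G)\to K(\Q[G])$ is an equivalence. This map factors through $K(R\#G)$. So the second map in the sequence of Lemma \ref{lem:corner} ii) is naturally split injective, and the proposition follows.
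\end{proof}

\section{\texorpdfstring{$K$}{K}-theory of augmented rings}\label{sec:aug}
\numberwithin{equation}{subsection}

Throughout this section $R$ is an ordinary unital ring. All other rings are dg rings, and modules, tensor products, Hom's and colimits are derived; see \cite{lur} for the foundations. We write $\Mod(S)$ for the derived $\infty$-category of right $S$-modules. Grading is homological, and $[1]$ raises degrees by one.

An \emph{$R$-ring} is a dg ring $S$ with a map $R\to S$, or equivalently an algebra in $R$-bimodules. We write $T(N)=\bigoplus_{i\ge0}N^{\otimes_Ri}$ for the free $R$-ring on a bimodule $N$. An \emph{augmentation} of $S$ is a map of $R$-rings $S\to R$. It gives splittings
\[
S=R\oplus\bar S,\qquad K(S)=K(R)\oplus\tK(S),
\]
where $\bar S$ is the fiber of the augmentation.

\subsection{Height}
Let $N$ be a left $R$-module. Its \emph{height} $\hgt N$ is the supremum of those $i$ for which $H_i(E\otimes_RN)\ne0$ for some ordinary right module $E$. Only the zero module has height $-\infty$. The height of a bimodule, or of a left module over an $R$-ring, is that of the underlying left $R$-module. The modules of height at most $a$ are closed under extensions and filtering colimits.

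If a right module $L$ has no homology above degree $b$, then it is the colimit of its truncations $\tau_{\ge-m}L$, each of which is a finite extension of shifted ordinary modules. Therefore
\begin{equation}\label{eq:height}
H_i(L\otimes_RN)=0\qquad(i>b+\hgt N).
\end{equation}
In particular $\hgt(N'\otimes_RN)\le\hgt N'+\hgt N$ for a bimodule $N'$.

\begin{lem}\label{lem:lift}
Let $n\ge1$ and let $S$ be an augmented $R$-ring with $\hgt\bar S\le-n$. Let $X$ be a perfect $S$-module and $P=X\otimes_SR$.
\begin{itemize}
\item[i)] If $P=0$, then $X=0$.
\item[ii)] Assume that $H_i(P)=0$ for $i<0$, and let $L$ be an $R$-module with $H_i(L)=0$ for $i>n-2$. Then every map $P\to L$ is homotopic to $\phi\otimes_SR$ for some $\phi:X\to L\otimes_RS$.
\end{itemize}
\end{lem}
\begin{proof}
Let $Z=\Hom_S(X,S)$. This is a perfect left $S$-module and $\hgt S\le0$, so $h=\hgt Z<\infty$. The skeleta of the bar construction give an exhaustive increasing filtration of $\bar S\otimes_SZ$ with graded pieces
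\[
\bar S\otimes_R(\bar S[1])^{\otimes_Ri}\otimes_RZ\qquad(i\ge0).
\]
Since $\hgt(\bar S[1])\le0$, we get $\hgt(\bar S\otimes_SZ)\le h-n$. Now consider the fiber sequence
\begin{equation}\label{seq:dual}
\bar S\otimes_SZ\to Z\to R\otimes_SZ=\Hom_R(P,R).
\end{equation}
If $P=0$, it gives $h\le h-n$. So $Z=0$, proving i).

In case ii), $P$ is a bounded complex of finitely generated projective modules in nonnegative degrees, so $\hgt\Hom_R(P,R)\le0$. Then $h\le\max(h-n,0)$, which forces $h\le0$ and $\hgt(\bar S\otimes_SZ)\le-n$. Tensoring \eqref{seq:dual} with $L$, we see that the base change map
\[
\Hom_S(X,L\otimes_RS)\to\Hom_R(P,L)
\]
has fiber $L\otimes_R\bar S\otimes_SZ$. By \eqref{eq:height} this fiber has no homology above degree $-2$. Hence the map is onto on $H_0$.
\end{proof}

\subsection{The group \texorpdfstring{$K_0$}{K0}}
We need the following well-known form of Lazard's theorem.

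\begin{lem}\label{lem:lazard}
A complex $W$ of flat $R$-modules concentrated in degrees $1,\dots,m$ is a filtering colimit of complexes of finitely generated free modules concentrated in the same degrees.
\end{lem}
\begin{proof}
We work in the ordinary category of complexes in these degrees. It suffices to factor each chain map $C\to W$, where $C$ consists of finitely presented modules, through a complex of finitely generated free modules. By flatness, $C_m\to W_m$ factors through such a module $F_m$. Replace $C_m$ by $F_m$, and $C_{m-1}$ by the pushout $C_{m-1}\oplus_{C_m}F_m$. Then repeat in degrees $m-1,\dots,1$.
\end{proof}

\begin{prop}\label{prop:k0}
Assume that $\wdim R\le d$, where $d\ge2$. If $S$ is an augmented $R$-ring with $\hgt\bar S\le-d$, then $\tK_0(S)=0$.
\end{prop}
\begin{proof}
Let $X$ be a perfect $S$-module. After a shift we may assume that $P=X\otimes_SR$ is a complex of finitely generated projective modules in degrees $0,\dots,m$. We show by induction on $m$ that $[X]$ is in the image of $K_0(R)$.

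If $m\le d-2$, Lemma \ref{lem:lift} ii) lifts the identity of $P$ to a map $X\to P\otimes_RS$. Its cofiber vanishes by Lemma \ref{lem:lift} i), and we are done.

Now let $m\ge d-1$. Put $H=H_0(P)$, and let $W$ be the fiber of the projection $q:P\to H$. Then $H_i(W)=0$ for $i<1$. For every ordinary left module $E$ there is an exact sequence
\[
\Tor^R_{i+1}(H,E)\to H_i(W\otimes_RE)\to H_i(P\otimes_RE).
\]
Both outer terms vanish for $i>m$, because then $i+1>d$. Thus $W$ is represented by a complex of flat modules in degrees $1,\dots,m$. Write $W=\colim_\lambda W_\lambda$ as in Lemma \ref{lem:lazard}, and let $q_\lambda:P\to H_\lambda$ be the cofiber of $W_\lambda\to P$. The modules $H_\lambda$ are perfect, and the colimit of the $q_\lambda$ is $q$.

Since $d\ge2$, Lemma \ref{lem:lift} ii) lifts $q$ to a map $X\to H\otimes_RS$. As $X$ is compact, this map comes from some
\[
\phi_\lambda:X\to H_\lambda\otimes_RS.
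\]
The maps $\phi_\lambda\otimes_SR$ and $q_\lambda$ become homotopic in the colimit. As $P$ is compact, they are homotopic after increasing $\lambda$. Then $X'=\fib(\phi_\lambda)$ is perfect, and
\[
X'\otimes_SR\simeq W_\lambda,\qquad[X]=[X']+[H_\lambda\otimes_RS].
\]
The inductive hypothesis applies to $X'[-1]$.
\end{proof}

\subsection{Attaching cells}
Let $B$ be an $R$-ring and $N\to B$ a map of $R$-bimodules. Form the pushout of $R$-rings
\begin{equation}\label{eq:cell}
B'=B\amalg_{T(N)}R,
\end{equation}
where $T(N)\to R$ is induced by the zero map. There is a canonical bimodule map $\cofib(N\to B)\to B'$.

\begin{lem}\label{lem:filt}
The cofiber of $\cofib(N\to B)\to B'$ has an exhaustive increasing filtration with graded pieces
\[
\cofib(N[1]\to B\otimes_RN[1]\otimes_RB)\quad\text{and}\quad B\otimes_R(N[1]\otimes_RB)^{\otimes_Rl}\quad(l\ge2).
\]
\end{lem}
\begin{proof}
Form \eqref{eq:cell} in increasingly filtered $R$-rings, with $B$ entering in filtration $0$ and $N$ in filtration $1$. The underlying object and the associated graded are monoidal functors which preserve colimits. On associated graded objects the map $N\to B$ is zero, for reasons of weight. So the associated graded of $B'$ is
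\[
B\amalg_RT(N[1])=\bigoplus_{l\ge0}B\otimes_R(N[1]\otimes_RB)^{\otimes_Rl}.
\]
That of $\cofib(N\to B)$ is $B\oplus N[1]$, and it maps in by the evident inclusion.
\end{proof}

The next proposition is a special case of \cite[Theorem A]{lt}. We give the argument, which is that of Land and Tamme, in order to keep track of the left $R$-module structure.

\begin{prop}\label{prop:cell}
There is an augmented $R$-ring $C$ such that $\bar C\simeq N\otimes_RB$ as left $R$-modules, and
\[
\cofib(K(B)\to K(B'))\simeq\Sigma\tK(C).
\]
\end{prop}
\begin{proof}
Write $T=T(N)$. Let $\cM$ be the stable $\infty$-category of triples $(X,Y,f)$, where $X\in\Mod(R)$, $Y\in\Mod(B)$, and $f:X\to Y$ is a map of the underlying $T$-modules. Colimits in $\cM$ are computed componentwise. The objects
\[
P_1=(R,R\otimes_TB,\mathrm{can}),\qquad P_2=(0,B,0)
\]
corepresent the functors $X$ and $Y$, so they are compact generators. The transformation $f$ is corepresented by the canonical map $P_2\to P_1$. Let $L$ be its cofiber and $C=\End(L)$. Then
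\begin{equation}\label{eq:corep}
\Hom(L,(X,Y,f))=\fib(f).
\end{equation}

A module structure on an object is a map into its endomorphism ring, so $\Mod$, with restriction of scalars, sends pushouts to pullbacks. By \eqref{eq:corep} we get
\[
L^\perp=\Mod(R)\times_{\Mod(T)}\Mod(B)=\Mod(B').
\]
The localization $\cM\to L^\perp$ sends $(0,Y,0)$ to $Y\otimes_BB'$, as one sees by passing to right adjoints. Also $\End(P_2)=B$ and $P_2^\perp=\Mod(R)$, with localization $(X,Y,f)\mapsto X$. So \eqref{seq:loc} gives two cofiber sequences
\[
K(C)\to K(\cM^c)\to K(B'),\qquad K(B)\to K(\cM^c)\to K(R).
\]
Computing the cofiber of $K(B)\oplus K(C)\to K(\cM^c)$ in two ways, we obtain
\[
\cofib(K(B)\to K(B'))\simeq\cofib(K(C)\to K(R)).
\]
Here $C\to R=\End_R(R)$ is induced by the first component of $L$.

The ring $R$ acts on the left on $P_1$ and $P_2$, compatibly with $P_2\to P_1$, and hence on $L$. This gives a section $R\to C$ of the map above. So $C$ is augmented and the last cofiber is $\Sigma\tK(C)$. Finally, the cofiber sequence of $R$-$T$-bimodules $N\otimes_RT\to T\to R$ shows that the second component of $L$ is $(N\otimes_RB)[1]$. By \eqref{eq:corep}, $C$ is the fiber of a map of left $R$-modules $R\to(N\otimes_RB)[1]$, and its projection to $R$ is the augmentation. Thus $\bar C\simeq N\otimes_RB$.
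\end{proof}

\subsection{Higher \texorpdfstring{$K$}{K}-groups}
The following tower should be compared with the tower of deformed tensor algebras in \cite{efi}.

\begin{prop}\label{prop:tower}
Let $n\ge1$ and let $S$ be an augmented $R$-ring with $\hgt\bar S\le-n$. Then $S$ is the colimit of a sequence of $R$-rings $R=B_0\to B_1\to\cdots$ such that
\[
\cofib(K(B_i)\to K(B_{i+1}))\simeq\Sigma\tK(C_i)
\]
for augmented $R$-rings $C_i$ with $\hgt\bar C_i\le-n-1$.
\end{prop}
\begin{proof}
Given a map of $R$-rings $B_i\to S$, put
\[
N_i=\fib(B_i\to S),\qquad B_{i+1}=B_i\amalg_{T(N_i)}R.
\]
The null-homotopy of $N_i\to S$ defines a map $B_{i+1}\to S$, and the composite
\begin{equation}\label{map:split}
\cofib(N_i\to B_i)\to B_{i+1}\to S
\end{equation}
is an equivalence. The map $N_i\to N_{i+1}$ factors through the fiber of this equivalence, so it is null. Hence $\colim_iB_i=S$.

We claim that $\hgt N_i\le-n-1$. This holds for $N_0=\bar S[-1]$. Assume it for $N_i$, and augment $B_i$ through $S$. The fiber sequence $N_i\to\bar B_i\to\bar S$ gives $\hgt\bar B_i\le-n$. Since the composite \eqref{map:split} is an equivalence, $N_{i+1}$ is equivalent to the cofiber of its first map. So it has the filtration of Lemma \ref{lem:filt}. Substituting $B_i=R\oplus\bar B_i$, we see that each graded piece is a sum of tensor products of at least two factors, each of which is $\bar B_i$ or $N_i[1]$. These factors have height at most $-n$. Thus $\hgt N_{i+1}\le-2n\le-n-1$, proving the claim.

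Proposition \ref{prop:cell} now provides $C_i$ with $\bar C_i\simeq N_i\otimes_RB_i$, which has height at most $-n-1$.
\end{proof}

\begin{thm}\label{thm:aug}
Assume that $\wdim R\le d$, where $d\ge2$. Let $n\ge1$ and let $S$ be an augmented $R$-ring with $\hgt\bar S\le-n$. Then
\[
\tK_j(S)=0\qquad(j\ge\max(0,d-n)).
\]
\end{thm}
\begin{proof}
We use induction on $j$, for all $n$ and $S$ at once. If $j=0$ then $n\ge d$, and Proposition \ref{prop:k0} applies. Let $j\ge1$, and take $B_i$ and $C_i$ as in Proposition \ref{prop:tower}. There are exact sequences
\[
K_j(B_i)\to K_j(B_{i+1})\to\tK_{j-1}(C_i).
\]
Since $j-1\ge\max(0,d-(n+1))$, the last group vanishes by induction. Hence $K_j(R)\to\colim_iK_j(B_i)=K_j(S)$ is onto.
\end{proof}

\section{The Nil groups \texorpdfstring{$NK_*$}{NK}}\label{sec:nil}

We return to ordinary rings and modules.

\subsection{Rings of finite weak dimension}

\begin{thm}\label{thm:tensor}
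Let $R$ be a unital ring with $\wdim R\le d$, where $d\ge2$. Let $M$ be an $R$-bimodule which is flat as a left module, and $T_R(M)$ its tensor algebra. Then
\[
K_n(R)\iso K_n(T_R(M))\qquad(n\ge d).
\]
In particular $NK_n(R)=0$ for $n\ge d$.
\end{thm}
\begin{proof}
By flatness $T_R(M)$ agrees with the derived tensor algebra $T(M)$, and $\hgt M[-1]\le-1$. The free functor $T$ preserves pushouts, so $T(M)=R\amalg_{T(M[-1])}R$. By Proposition \ref{prop:cell}, $\tK_n(T(M))=\tK_{n-1}(C)$ for an augmented $R$-ring $C$ with $\bar C\simeq M[-1]$. This group vanishes for $n-1\ge d-1$, by Theorem \ref{thm:aug}.
\end{proof}

\begin{coro}\label{cor:smooth}
Let $k$ be a field and $R$ a unital $k$-algebra which has finite flat dimension over $R\otimes_kR^{op}$. Then $R$ is $K$-regular.
\end{coro}
\begin{proof}
The hypothesis passes to $R[t]$, so it suffices to show that $NK_n(R)=0$ for all $n\in\Z$. Let $d\ge2$ bound the flat dimension in question. If $F\supset k$ is a field, then $\Tor_*^{R\otimes_kF}(E,E')=HH_*(R/k,E'\otimes_FE)$, whence $\wdim(R\otimes_kF)\le d$.

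For every unital $k$-algebra $A$, multiplication by $\{z\}$ is a natural injection
\[
K_n(A)\to K_{n+1}(A\otimes_kk(z)).
\]
Indeed, by the fundamental theorem, multiplication by $\{z\}$ followed by the boundary map for $A[z]\to A[z,z^{-1}]$ is injective. That boundary map factors through $K_{n+1}(A\otimes_kk(z))$, since $A[z]$ and $A\otimes_kk[z]_{(z)}$ have the same perfect complexes supported at $z=0$. Iterating, we embed $NK_n(R)$ in $NK_{n+s}(R\otimes_kk(z_1,\dots,z_s))$. For $n+s\ge d$ the latter group is zero by Theorem \ref{thm:tensor}.
\end{proof}

\subsection{\texorpdfstring{$C^*$}{C*}-algebras and their crossed products}

\begin{thm}\label{thm:cross}
Let $G$ be a monoid of dimension at most $c$, and let $G\times\N$ act on a unital ring $A$. The map
\[
K_n(A\#G)\to K_n(A\#(G\times\N))
\]
is an isomorphism in the following cases:
\begin{itemize}
\item[i)] $A$ is a $\Q$-algebra with the \textup{SFP}, and $n\ge c+1$.
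\item[ii)] $A$ is a $C^*$-algebra, and $n\ge c$.
\end{itemize}
\end{thm}
\begin{proof}
In case i), let $R$ be obtained from $A$ by Proposition \ref{prop:susp2}. By Lemma \ref{lem:wdim}, $\wdim(R\#G)\le c+2$. If $t$ is the generator of $\N$, then $R\#(G\times\N)$ is the tensor algebra of the $R\#G$-bimodule $(R\#G)t$, which is free on the left. So by Theorem \ref{thm:tensor},
\[
K_{n+1}(R\#G)\iso K_{n+1}(R\#(G\times\N))\qquad(n+1\ge c+2).
\]
The map of the theorem is a direct summand of this one. Part ii) follows from i) and Proposition \ref{prop:susp1}.
\end{proof}

For example, $NK_n(\fA\#G)=0$ for every action of a group $G$ on a unital $C^*$-algebra $\fA$ and all $n\ge\hd_\Q G$.

\begin{thm}\label{thm:main}
Let $\fA$ be a $C^*$-algebra, $r\ge1$ and $n\ge r-1$. Then
\[
K_n(\fA)\iso K_n(\fA[t_1,\dots,t_r]).
\]
If $\fA$ is unital and $J\triqui\fA$ is saturated, then also
\[
K_n(\fA:J)\iso K_n(\fA[t_1,\dots,t_r]:J[t_1,\dots,t_r]).
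\]
\end{thm}
\begin{proof}
These maps are naturally split injective; write $C_n(\fA)$ and $C_n(\fA:J)$ for their cokernels. Assume first that $\fA$ is unital. Apply Theorem \ref{thm:cross} ii) to the trivial actions with $G=\N^c$, for $c=0,\dots,r-1$. This gives $C_n(\fA)=0$. In the same way, Proposition \ref{prop:sfp} and Theorem \ref{thm:cross} i) give $C_{n+1}(\fA/J)=0$. The exact sequence
\[
C_{n+1}(\fA/J)\to C_n(\fA:J)\to C_n(\fA)
\]
proves the second assertion.

An arbitrary $\fA$ is a saturated ideal of its $C^*$-unitalization. It is $H$-unital, and hence so is its tensor product with the unital algebra $\Q[t_1,\dots,t_r]$. Since $H$-unital $\Q$-algebras satisfy excision \cite{sw}, the first assertion follows from the second.
\end{proof}

The second assertion applies in particular to the operator ideals $J_S$ of Examples \ref{exas:sat}.

\begin{coro}\label{cor:pv}
Let $\alpha$ be an automorphism of a unital $C^*$-algebra $\fA$. The sequence \eqref{intro:pv} is exact for all $n\ge0$. For $\alpha=\mathrm{id}$ we have
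\[
K_n(\fA[t,t^{-1}])\cong K_n(\fA)\oplus K_{n-1}(\fA)\qquad(n\ge0).
\]
\end{coro}
\begin{proof}
By the twisted Bass--Heller--Swan theorem \cite{ls}, the spectrum $K(\fA\#\Z)$ is the direct sum of the cofiber of $1-\alpha_*:K(\fA)\to K(\fA)$ and the cofibers of the two maps $K(\fA)\to K(\fA\#\N)$, where $\N$ acts through $\alpha$ and through $\alpha^{-1}$. The last two maps are split injective. By Theorem \ref{thm:cross} ii), their cofibers have no homotopy in nonnegative degrees.
\end{proof}

\subsection{Sharpness of the bound for general rings}

\begin{lem}\label{lem:extend}
Let $A$ be a countable unital $\Q$-algebra with a trace $\tau:A\to\Q$. Let $a,b,c$ be matrices over $A$ with $ab=0$ and $bc=0$. Then $A$ is a corner of a countable unital $\Q$-algebra $A'$ to which $\tau$ extends as a trace, and over which $b=b_1b_2$ with $ab_1=0$ and $b_2c=0$.
\end{lem}
\begin{proof}
Let $b$ have size $m\times p$. Let $U$ be the left module of rows of length $m$, modulo the submodule generated by the rows of $a$. Let $V$ be the right module of columns of length $p$, modulo the submodule generated by the columns of $c$. The formula $\langle u,v\rangle=ubv$ defines a bimodule map $U\otimes_\Q V\to A$. Consider the ring of the associated Morita context,
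\[
A'=\begin{pmatrix}A&U\\V&\Q\oplus(V\otimes_AU)\end{pmatrix}.
\]
Its multiplication is determined by $uv=\langle u,v\rangle$ and $vu=v\otimes u$, and $1\in\Q$ is the unit of the lower corner. Extend $\tau$ by zero on $U$, $V$ and $\Q$, and by
\[
\tau(v\otimes u)=\tau(\langle u,v\rangle).
\]
Because $\tau$ is a trace on $A$, this is well defined and is a trace on $A'$. Let $b_1$ be the column formed by the $m$ standard generators of $U$, and $b_2$ the row formed by the $p$ standard generators of $V$. Then $b_1b_2=b$. The entries of $ab_1$ and of $b_2c$ are the defining relations of $U$ and $V$, so they vanish.
\end{proof}

\begin{thm}\label{thm:sharp}
For each $d\ge2$ there is a unital $\Q$-algebra $R$ such that $\wdim R\le d$ and $NK_{d-1}(R)\ne0$.
\end{thm}
\begin{proof}
Start with $A_0=\Q[\epsilon]/(\epsilon^2)$ and $\tau(x+y\epsilon)=y$. Apply Lemma \ref{lem:extend} repeatedly to obtain nonunital inclusions $A_0\subset A_1\subset\cdots$. As the algebras are countable, we can arrange that every triple $a,b,c$ over every $A_i$ with $ab=0$ and $bc=0$ is treated at some stage. The union $A_\infty$ has local units and the FP. By Lemma \ref{lem:fp}, $R=A_\infty\oplus\Q$ has weak dimension at most $2$. The trace $\tau$ extends to $R$, and
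\[
g\mapsto\tau\bigl(\Tr(g(0)^{-1}g'(0))\bigr)\qquad(g\in GL(R[t]))
\]
defines a homomorphism $K_1(R[t])\to\Q$. It vanishes on $K_1(R)$ and sends $1+\epsilon t$ to $1$. So $NK_1(R)\ne0$, which is the case $d=2$.

In general $\wdim R[\Z^{d-2}]\le d$ by Lemma \ref{lem:wdim}. By the fundamental theorem, $NK_1(R)$ is a direct summand of $NK_{d-1}(R[\Z^{d-2}])$.
\end{proof}

\begin{rem}
In \cite{vog} a ring is called regular on the right if all of its modules are obtained from the finitely generated projective ones by filtering colimits and the two-out-of-three rule for short exact sequences. By Lazard's theorem, this holds for rings of finite weak dimension. So the case $d=2$ of Theorem \ref{thm:sharp} is a counterexample to \cite[Theorem 2]{vog} as stated there. It also shows that the remaining cases of Rosenberg's conjecture cannot be deduced from the finiteness of $\wdim\fA$ alone.
\end{rem}

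\begin{thebibliography}{99}
\bibitem{ac} B. Abadie and G. Corti\~nas, \emph{Homotopy invariance through small stabilizations}, arXiv:1212.5901.
\bibitem{aok1} K. Aoki, \emph{$K$-theory of rings of continuous functions}, arXiv:2402.05257.
\bibitem{aok2} K. Aoki, \emph{Rosenberg's conjecture for the first negative $K$-group}, arXiv:2409.09651.
\bibitem{bgt} A. Blumberg, D. Gepner and G. Tabuada, \emph{A universal characterization of higher algebraic $K$-theory}, Geom. Topol. 17 (2013), 733--838.
\bibitem{bl} R. Burklund and I. Levy, \emph{On the $K$-theory of regular coconnective algebras}, Selecta Math. 29 (2023).
\bibitem{cor} G. Corti\~nas, \emph{Cyclic homology, tight crossed products, and small stabilizations}, J. Noncommut. Geom. 8 (2014).
\bibitem{cp} G. Corti\~nas and N. C. Phillips, \emph{Algebraic $K$-theory and properly infinite $C^*$-algebras}, arXiv:1402.3197.
\bibitem{ct} G. Corti\~nas and A. Thom, \emph{Algebraic geometry of topological spaces I}, Acta Math. 209 (2012), 83--131.
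\bibitem{efi} A. I. Efimov, \emph{Theorem of the heart for Weibel's homotopy $K$-theory}, arXiv:2603.08653.
\bibitem{gkt} E. Gardella, K. Kitamura and H. Thiel, \emph{Semiprime ideals in $C^*$-algebras}, arXiv:2311.17480.
\bibitem{lt} M. Land and G. Tamme, \emph{On the $K$-theory of pushouts}, arXiv:2304.12812.
\bibitem{ls} W. L\"uck and W. Steimle, \emph{A twisted Bass--Heller--Swan decomposition for the algebraic $K$-theory of additive categories}, Forum Math. 28 (2016), 129--174.
\bibitem{lur} J. Lurie, \emph{Higher algebra}, 2017.
\bibitem{mah} S. Mahanta, \emph{Algebraic $K$-theory, $K$-regularity, and $T$-duality of $\mathcal{O}_\infty$-stable $C^*$-algebras}, arXiv:1311.4720.
\bibitem{nee} A. Neeman, \emph{The connection between the $K$-theory localization theorem of Thomason, Trobaugh and Yao and the smashing subcategories of Bousfield and Ravenel}, Ann. Sci. \'Ecole Norm. Sup. 25 (1992), 547--566.
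\bibitem{ped} G. K. Pedersen, \emph{$C^*$-algebras and their automorphism groups}, Academic Press, 1979.
\bibitem{ros} J. Rosenberg, \emph{The algebraic $K$-theory of operator algebras}, $K$-Theory 12 (1997), 75--99.
\bibitem{ros2} J. Rosenberg, \emph{Comparison between algebraic and topological $K$-theory for Banach algebras and $C^*$-algebras}, Handbook of $K$-theory, Springer, 2005, 843--874.
\bibitem{schl} M. Schlichting, \emph{Negative $K$-theory of derived categories}, Math. Z. 253 (2006), 97--134.
\bibitem{sw} A. Suslin and M. Wodzicki, \emph{Excision in algebraic $K$-theory}, Ann. of Math. 136 (1992), 51--122.
\bibitem{vog} P. Vogel, \emph{Regular exact categories and algebraic $K$-theory}, arXiv:2504.08488.
\bibitem{wag} J. B. Wagoner, \emph{Delooping classifying spaces in algebraic $K$-theory}, Topology 11 (1972), 349--370.
\bibitem{wald} F. Waldhausen, \emph{Algebraic $K$-theory of generalized free products}, Ann. of Math. 108 (1978), 135--256.
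\bibitem{wod} M. Wodzicki, \emph{Homological properties of rings of functional-analytic type}, Proc. Nat. Acad. Sci. U.S.A. 87 (1990), 4910--4911.
\end{thebibliography}

\end{document}
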